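\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cEnd}{\mathcal{E}nd\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
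\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Hecke operators in positive characteristic]{Hecke operators over local fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve of genus $g\ge 2$ over a local field $F$. Etingof, Frenkel and Kazhdan conjectured that the Hecke operators on square integrable half-densities on the moduli space of $G$-bundles over $X$ are compact. We settle this question for $G=PGL_n$ when $F$ has characteristic $p>0$. If $p$ divides $n$, the conjecture is false: no Hecke operator is compact. If $p$ does not divide $n$, the Hecke operators are compact, normal and commute. We also prove that compactness holds for all $p$ and $n$ once the determinant is fixed. Nothing is assumed about the reduction of $X$.
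\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a local field and let $X$ be a smooth, projective, geometrically connected curve of genus $g\ge 2$ over $F$. For a split simple group $G$, let $M$ be the moduli space of regularly stable $G$-bundles on $X$. A point $x\in X(F)$ and a dominant coweight $\lambda\ne 0$ determine a Hecke operator $H_\lambda$, which integrates a half-density on $M(F)$ over the modifications of type $\lambda$ at $x$. These operators originate in work of Braverman--Kazhdan \cite{BK1} and Kontsevich \cite{Ko}. The analytic Langlands correspondence of Etingof, Frenkel and Kazhdan rests on their \emph{compactness conjecture} (\cite{EFK}, Conjecture 1.2), which asserts that over any local field the $H_\lambda$ extend to commuting compact normal operators on $L^2(M(F))$.

Compactness has been studied for $G=PGL_2$, with parabolic structures allowed, in the following settings:

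(1) on $\pp^1$, by Etingof, Frenkel and Kazhdan (\cite{EFK2}),

(2) on complex curves of genus one, by Klyuev (\cite{Kl}), and

(3) over local fields, by means of proper moduli spaces of parabolic bundles, in the recent preprint \cite{C}.

We consider $G=PGL_n$ for every $n\ge 2$, without parabolic structures, over a field $F$ of characteristic $p>0$. The answer turns out to depend on $p$ (Theorem \ref{mainB}):
$$
H_\lambda \text{ is compact}\quad\Longleftrightarrow\quad p\nmid n .
$$
When $p\nmid n$ the operators are also normal and commute, as predicted. When $p\mid n$ the conjecture fails for every $X$, $x$ and $\lambda$. The obstruction is the class of the determinant in $J(F)/nJ(F)$, where $J$ is the Jacobian. Hecke modifications at $x$ preserve this class, and for $p\mid n$ it is a continuous parameter. This is the only obstruction, in the sense that on the moduli space of bundles with \emph{fixed} determinant the Hecke operators are compact for all $p$ and $n$ (Theorem \ref{mainA}). We claim no priority for the affirmative statements when $n=2$.

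The proof of compactness starts from a positive half-density $f$ such that $Hf\le Cf$ for the fundamental Hecke operators $H$. We obtain $f$ by pushing forward a compactly supported form from an atlas of the moduli stack, so it is a Schwartz half-density in the sense of \cite{BK2}. A Hecke operator moves the support of this form towards more unstable bundles. We move it back by rescaling extension classes, at the price of a geometric series. The $\Gm$-action involved is the one used by Drinfeld and Gaitsgory in \cite{DG}. We then approximate a high power of $H$ by truncated operators of finite rank; truncations and high powers are also used in \cite{C}.

The difficulty is to show that $f$ is finite, since neither resolution of singularities nor a smooth model of $X$ is available. We prove that $f$ is square integrable. Such a property was conjectured in \cite{BK2}, and was proved by Kazhdan and Polishchuk \cite{KP} for parabolic $PGL_2$-bundles on $\pp^1$. As in Benoist--Kobayashi \cite{BeK}, the point is to estimate matrix coefficients of a torus by sums of absolute values of weights. A valuative criterion reduces the estimate to a statement about two families of bundles over a formal disc with the same generic fiber. We join the families by a chain of elementary modifications along the closed fiber, in the manner of Langton \cite{La}, and assemble the chain into a flat family over a surface, as in the theory of S-completeness \cite{AHH}. The weights are then computed by Riemann--Roch.

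Sections 2 and 3 describe the Hecke operators on the two moduli spaces and state the theorems. Section 4 constructs $f$, and section 5 proves that it is square integrable. The unstable strata are treated in section 6. We prove compactness for fixed determinant in section 7, and deduce the result for $PGL_n$ in section 8.

\section{Hecke operators}

From now on $F$ is a local field of characteristic $p>0$, with ring of integers $O_F$, uniformizer $\varpi$ and residue field of order $q$. Let $k$ be an algebraic closure of $F$. We fix $n\ge2$, a point $x\in X(F)$ and a local parameter $\zeta$ at $x$. Stability always means stability over $k$.

The $F$-points of a smooth variety form an analytic manifold, in which nowhere dense subvarieties have measure zero. Smooth morphisms induce submersions. A line bundle $\mathcal L$ gives real line bundles $|\mathcal L|^s$ on the $F$-points, and half-densities are the sections of $|\omega|^{1/2}$, where $\omega$ is the canonical bundle. All $L^2$-spaces are spaces of complex half-densities.

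Let $\cB$ be the stack of $PGL_n$-bundles on $X$, or equivalently of Azumaya algebras of degree $n$. Let $M\subset\cB$ be the smooth variety of stable bundles with trivial automorphism group scheme.

\begin{lemma}\label{dense}
$M$ is dense in $\cB$.
\end{lemma}
\begin{proof}
We work over $k$. Take general line bundles $\xi_1,\dots,\xi_n$ of any given total degree, with degrees differing by at most one. Since $g\ge 2$, we have $H^0(\xi_i^{-1}\xi_j\eta)=0$ for $i\ne j$ and $\eta\in J(k)[n]$. Let $E$ be an extension of $\xi_1$ by $\bigoplus_{i>1}\xi_i$ whose components $e_i$ are all nonzero. Then $\Hom(E,E\otimes\eta)=0$ for nontrivial $\eta$. Also $H^0(\cEnd E/\cO)$ is the kernel of the map $(c_i)\mapsto((c_i-c_1)e_i)$ on $k^n/k$, which is zero. Both vanishings are open conditions, and a stable bundle satisfying them defines a point of $M$. The stack of vector bundles of given rank and degree is irreducible, so the lemma follows.
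\end{proof}

For a dominant coweight $\lambda$, let $\cZ_\lambda$ classify pairs of bundles which are identified over $X-x$ and have relative position exactly $\lambda$ at $x$. The projections $\sigma,\tau:\cZ_\lambda\to\cB$ are smooth, and their fibers are forms of Schubert cells in the affine Grassmannian. For the fundamental coweights $\epsilon_r=(1^r,0^{n-r})$, $0<r<n$, the fibers are forms of Grassmannians.

At a point of $\cZ_\lambda$, let $\fa$ and $\fb$ be the completed stalks at $x$ of the two Azumaya algebras. They are lattices in one algebra, and each is its own annihilator for the pairing $\mathrm{Res}\,\mathrm{Trd}(ab)\,d\zeta$. The relative tangent spaces of $\sigma$ and $\tau$ are $\fa/(\fa\cap\fb)$ and $\fb/(\fa\cap\fb)$, so they are dual to each other. Hence $\omega_\sigma\otimes\omega_\tau\cong\cO$, and
\begin{equation}\label{BD}
|\tau^*\omega|^{1/2}\cong|\sigma^*\omega|^{1/2}\otimes|\omega_\sigma| .
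\end{equation}
This is an explicit form of the Beilinson--Drinfeld isomorphism (\cite{EFK}, Theorem 1.1; see also \cite{Ka}). Units on $\cZ_\lambda$ are locally constant, so another normalization would only change it by a constant on each component. The \emph{Hecke operator} is
$$H_\lambda\varphi=\sigma_*\tau^*\varphi ,$$
where $\varphi$ is extended by zero outside $M(F)$. It is defined on all nonnegative measurable half-densities, provided we allow the value $+\infty$. The following identities are known (\cite{BK1}, \cite{EFK}); we check them for \eqref{BD}.

\begin{lemma}\label{comm}
Let $\lambda^*=-w_0\lambda$. For nonnegative $\varphi,\varphi'$ we have $\langle H_\lambda\varphi,\varphi'\rangle=\langle\varphi,H_{\lambda^*}\varphi'\rangle$, and $H_\lambda H_\mu\varphi=H_{\lambda+\mu}\varphi$ almost everywhere.
\end{lemma}
\begin{proof}
Both sides of the first identity equal the integral of $\tau^*\varphi\cdot\sigma^*\varphi'$ over $\cZ_\lambda(F)$. For the second, recall that $\cZ_{\lambda+\mu}$ is a dense open substack of $\cZ_\lambda\times_\cB\cZ_\mu$. On it the three lattices $\fa,\fb,\fc$ have a common root space decomposition, and in each root space $\fb$ lies between $\fa$ and $\fc$. The subspaces
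$$(\fa\cap\fb)/(\fa\cap\fc)\cong\fb/(\fb\cap\fc),\qquad(\fb\cap\fc)/(\fa\cap\fc)\cong\fb/(\fa\cap\fb)$$
annihilate each other. So the pairing for $(\fa,\fc)$ is block triangular, with the pairings for $(\fa,\fb)$ and $(\fb,\fc)$ as diagonal blocks. Thus \eqref{BD} is compatible with composition, and Tonelli's theorem applies.
\end{proof}

\section{Bundles with fixed determinant}

The points of $M(F)$ include Azumaya algebras with nontrivial Brauer class, so we need twisted vector bundles. Fix an Azumaya algebra $\cA$ of degree $n$ and a line bundle $L$ on $X$. Over $k$ we can write $\cA=\cEnd E_0$, and $E\mapsto E\otimes E_0^*$ identifies coherent sheaves with coherent right $\cA$-modules. We use the same letter for a module and the corresponding sheaf, and define its rank, degree and stability through the sheaf. The determinant of a module $E$ of rank $n$ is $\det E\otimes\det E_0^{-1}$. It is given by the reduced norm, hence is defined over $F$.

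In sections 3--7, a \emph{bundle} is a locally free $\cA$-module of rank $n$ in this sense, and $\Hom$, $\Ext$ and Quot schemes refer to $\cA$-modules. Let $\cN_j$ be the stack of bundles whose determinant is the point $L(jx)$ of $\Pic_{X/F}$, rigidified by the scalars $\Gm$. Tensoring with $\cO(x)$ identifies $\cN_j$ with $\cN_{j+n}$, and we put
$$\cN=\coprod_{j\in\zz/n}\cN_j .$$
For any sheaf $E$ of positive rank the trace $\Ext^1(E,E)\to H^1(\cO)$ is onto, because its dual is the inclusion of the scalars $H^0(K_X)$ in $\Hom(E,E\otimes K_X)$. So $\cN$ is smooth even if $p\mid n$, and its tangent space at $E$ is the kernel of the trace. Each $\cN_j$ is geometrically irreducible. Its stable locus is a dense open smooth variety. Let $\bN$ be the manifold of those $F$-points of the stable locus of $\cN$ which are represented by bundles over $F$.

The correspondences $\cZ_\lambda$ lift to $\cN$ with the same fibers. Therefore \eqref{BD} defines operators $H_\lambda$ on $\bN$, and Lemma \ref{comm} holds for them. Our main results are the following.

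\begin{theorem}\label{mainA}
For all $p$, $n$, $\cA$ and $L$, the $H_\lambda$ with $\lambda\ne0$ define commuting compact normal operators on $L^2(\bN)$, and $H_\lambda^*=H_{\lambda^*}$.
\end{theorem}

\begin{theorem}\label{mainB}
\begin{enumerate}
\item If $p\nmid n$, the $H_\lambda$ with $\lambda\ne 0$ define commuting compact normal operators on $L^2(M(F))$, and $H_\lambda^*=H_{\lambda^*}$.
\item Suppose $p\mid n$. Let $\lambda$ be any dominant coweight and let $M'\subset M$ be any dense Zariski open subset. Then no compact operator on $L^2(M(F))$ agrees with $H_\lambda$ on the locally constant half-densities with compact support in $M'(F)$.
\end{enumerate}
\end{theorem}

The next four sections prove Theorem \ref{mainA}. The proof of Theorem \ref{mainB}(2), given in section \ref{detclass}, does not depend on them.

\section{Test forms}

\begin{definition}
A \emph{chart} is a smooth variety $U$ over $F$, possibly disconnected, with a family of bundles such that the classifying map $u:U\to\cN$ is smooth. A \emph{test form} on $U$ is a nonnegative, locally constant, compactly supported section $\psi$ on $U(F)$ of
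$$|\omega_U|\otimes|u^*\omega|^{-1/2}=|\omega_u|\otimes|u^*\omega|^{1/2}.$$
\end{definition}

Integration along the fibers gives a half-density $u_*\psi$ on $\bN$ with values in $[0,\infty]$. Every bundle over $F$ occurs at an $F$-point of some chart, for instance of the Quot scheme used in section \ref{sq}.

A test form can be moved from one chart to another. Let $u':U'\to\cN$ be a second chart, and let $\Omega\subset U'(F)$ be an open set in which every bundle of $\supp\psi$ occurs. The projections $\pi,\pi'$ of $U\times_\cN U'$ are smooth, and $\pi(\pi'^{-1}\Omega)$ contains $\supp\psi$. By a partition of unity there is a test form $\hat\psi$ supported in $\pi'^{-1}\Omega$ with $\pi_*\hat\psi=\psi$. For a locally constant function $h\ge0$ on $U(F)$, we call
\begin{equation}\label{transfer}
\pi'_*(\pi^*h\cdot\hat\psi)
\end{equation}
the \emph{transfer} of $h\psi$. It is a test form supported in $\Omega$, and it has the same direct image on $\bN$ as $h\psi$. In particular,
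\begin{equation}\label{compare}
u_*\psi\le C\,u'_*\psi'\qquad\text{for any test form $\psi'$ which is positive on $\Omega$.}
\end{equation}

Call a bundle \emph{moderate} if $\mu_{\max}-\mu_{\min}\le(n-1)(2g-2)$. The moderate bundles form a quasi-compact open substack of $\cN$.

\begin{lemma}\label{psi0}
There is a test form $\psi_0$ such that every moderate bundle over $F$ occurs at a point where $\psi_0>0$.
\end{lemma}
\begin{proof}
Fix $j$. For $m$ large, $\mathcal{H}om(E,\cA(mx))$ is globally generated for all moderate $E$ in $\cN_j$. Since $F$ is infinite, such an $E$ defined over $F$ embeds in $\cA(mx)$ over $F$. The submodules of $\cA(mx)$ of rank $n$ and determinant $L(jx)$ are all locally free, and they form a projective scheme $Q$. For any chart $U$ the map $U\times_\cN Q\to Q$ is smooth, hence open on $F$-points. So the bundles near any given point of $Q(F)$ occur in a compact open subset of a chart. As $Q(F)$ is compact, finitely many such subsets suffice.
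\end{proof}

We fix $\psi_0$ and put $f=u_*\psi_0$. Then $f>0$ everywhere on $\bN$.

\section{Square integrability}\label{sq}

In this section we prove that $f$ is finite almost everywhere.

\begin{proposition}\label{L2}
For every test form $\psi$ we have $u_*\psi\in L^2(\bN)$.
\end{proposition}

\subsection{Reduction to a torus}
We may assume that $\psi$ lies over a quasi-compact open substack $\cN'\subset\cN_j$. Let $d$ be the degree of its bundles, and let $c\ge0$ be an upper bound for the degrees of their subsheaves over $k$. The subsheaves $A$ of degree at least $d-c$ form a bounded family. Choose $G=\cA(-mx)$ with $m$ so large that
\begin{equation}\label{reg}
\Ext^1(G,A)=0\quad\text{and}\quad\Hom(G,A)\otimes G\to A\ \text{ is onto}
\end{equation}
for all these $A$. Let $V$ be an $F$-vector space of dimension $\chi(G,E)$, $E\in\cN'$, with a basis $(e_a)$. Let $\bar U$ be the scheme of quotients $V\otimes G\to E$ of rank $n$ and determinant $L(jx)$ such that $V\cong\Hom(G,E)$ and $\Ext^1(G,E)=0$. We allow $E$ to have torsion. The scheme $\bar U$ is smooth, and there is an exact sequence
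\begin{equation}\label{tangent}
0\to\End E\to\End V\to T_E\bar U\to\Ext^1(E,E)\to H^1(\cO)\to0 .
\end{equation}
The open subset $U$ where $E\in\cN'$ is a torsor over $\cN'$ under $\Gamma=PGL(V)$.

By \eqref{compare} we may take $\psi$ to be a $\Gamma(O_F)$-invariant test form on $U$. Let $K$ be its support. A Haar measure on $\Gamma(F)$ trivializes $|\omega_u|$ and turns $\psi$ into a half-density on $U(F)$, and then
$$\|u_*\psi\|^2=\int_{\Gamma(F)}\langle\gamma^*\psi,\psi\rangle\,d\gamma .$$
For $t=(t_a)$ in the diagonal torus $T\subset\Gamma$, put
$$\|t\|=\max_{a,b}|t_a/t_b|,\qquad\Delta(t)=\prod_{a<b}\max(|t_a/t_b|,|t_b/t_a|).$$
Embed $U$ equivariantly in a projective space whose coordinates $y_i$ are eigenvectors for the diagonal matrices. The standard metric of the projective space induces norms on the tangent spaces of $U(F)$ and a measure $dv$. The double coset $\Gamma(O_F)t\Gamma(O_F)$ has volume at most $C\Delta(t)$. So the Cartan decomposition gives
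$$\|u_*\psi\|^2\le C\sum_{t\in T(F)/T(O_F)}\Delta(t)\int_{K\cap t^{-1}K}|\det dt_v|^{1/2}\,dv .$$
Let $\Lambda(t,v)=\max_{r\ge0}\|\wedge^r dt_v\|$. Since $\sum_t\|t\|^{-1}$ converges, Proposition \ref{L2} follows from the next two lemmas.

\begin{lemma}\label{bezout}
The integral $\int_{U(F)}\Lambda(t,v)\,dv$ is bounded independently of $t$.
\end{lemma}
\begin{proof}
If $|y_i(v)|$ is maximal, the differentials of the $y_l/y_i$ generate the unit ball of $T_v^*U$. Hence, with $e=\dim U$, the density $\Lambda(t,v)\,dv$ is at each point equal to one of the densities
$$|dh_1\wedge\dots\wedge dh_r\wedge t^*dh_{r+1}\wedge\dots\wedge t^*dh_e| ,$$
where the $h_i$ are ratios of coordinates and $\Phi_t=(h_1,\dots,h_r,t^*h_{r+1},\dots,t^*h_e)$ takes a value in $O_F^e$ at that point. Now $\Phi_t$ is $\Phi_1$ followed by a diagonal linear map. So the number of points in a fiber at which $\Phi_t$ is \'etale is at most the degree of $\Phi_1$. This degree bounds the integral of the above density over $\Phi_t^{-1}(O_F^e)$. There are finitely many choices of $r$ and the $h_i$.
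\end{proof}

\begin{lemma}\label{distort}
There is a constant $C$ such that, whenever $v\in K$ and $tv\in K$,
\begin{equation}\label{key}
\Delta(t)\,\|t\|\,|\det dt_v|^{1/2}\le C\,\Lambda(t,v).
\end{equation}
\end{lemma}

\subsection{A valuative criterion}
We test \eqref{key} on formal arcs over $k$. This is why the reduction of $X$ plays no role.

\begin{lemma}\label{val}
Let $P\to W$ be a morphism of quasi-projective varieties over $F$ with $P$ smooth, and let $a,b_0=1,b_1,\dots,b_r$ be regular functions on $P$. Suppose that $|a|\le\max|b_i|$, for the $z$-adic absolute value, at every $k((z))$-point of $P$ which lies over a $k[[z]]$-point of $W$. Then $|a|/\max|b_i|$ is bounded on the preimage in $P(F)$ of any compact subset of $W(F)$.
\end{lemma}
\begin{proof}
Choose a normal variety $\bar P$, projective over $W$ and containing $P$ as a dense open subset, on which $(b_0:\dots:b_r)$ extends to a morphism to $\pp^r$. Let $\bar P_i$ be the preimage of the $i$-th standard affine open set. Suppose that $a/b_i$ has a pole along a divisor of $\bar P_i$. A general curve through a general point of this divisor then gives an arc on which $|a|>|b_i|=\max|b_l|$, contrary to the hypothesis. So $a/b_i$ is regular on $\bar P_i$, and $|a|/\max|b_i|$ extends continuously to $\bar P(F)$. The map $\bar P(F)\to W(F)$ is proper.
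\end{proof}

Apply this to the map $T\times U\to U\times U$, $(t,v)\mapsto(v,tv)$, over products of open sets on which the tangent bundle is trivial. There the square of either side of \eqref{key} is, up to locally bounded factors, a maximum of absolute values of finitely many regular functions. So it suffices to prove \eqref{key} with $C=1$ when
$$t\in T(k((z))),\qquad v\in U(k[[z]]),\qquad tv\in U(k[[z]]),$$
the norms being those defined by the tangent lattices over $k[[z]]$. Multiplying $t$ by an element of $T(k[[z]])$, we may assume that $t=(z^{\nu_a})$.

\subsection{Modification along the closed fiber}
\begin{proof}[Proof of Lemma \ref{distort}]
The points $v$ and $tv$ give bundles $E,E'$ on $X\times\Spec k[[z]]$ with the same generic fiber. The modules $\Hom(G,E)$ and $\Hom(G,E')$ have bases $(e_a)$ and $(z^{-\nu_a}e_a)$. Let $\bar E,\bar E'$ be the closed fibers. Consider the chain of elementary modifications
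$$E_i=E\cap z^iE'\quad(i\in\zz),\qquad\cR=\bigoplus_iE_i .$$
Let $s:E_i\to E_{i-1}$ be the inclusion and let $s':E_i\to E_{i+1}$ be multiplication by $z$. Then $\cR$ is a graded coherent sheaf on $X\times\Spec R$, where $R=k[[z]][s,s']/(ss'-z)$. Setting $s=1$ gives $E$, and setting $s'=1$ gives $E'$.

The sheaves $A_i=E_i/zE_{i-1}$ form a decreasing filtration of $\bar E$, and the sheaves $B_i=E_i/E_{i+1}$ form an increasing filtration of $\bar E'$. The fiber of $\cR$ at the origin $s=s'=0$ is $\bigoplus\gr_i$, where
$$\gr_i=A_i/A_{i+1}=B_i/B_{i-1}.$$
Since $s'$ is injective on $\cR$ and $s$ is injective on $\cR/s'\cR=\bigoplus A_i$, the sheaf $\cR$ is flat over $R$ at the origin. Away from the origin it is a pull-back of $E$ or $E'$, so it is flat everywhere.

We have $\deg A_i=d-\deg B_{i-1}\ge d-c$. Hence \eqref{reg} holds for $A_i$ and for its quotient $\gr_i$, and thus for all fibers of $\cR$. The $R$-module
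$$\Hom(G,\cR)=\bigoplus_i\big(\Hom(G,E)\cap z^i\Hom(G,E')\big)$$
is free on the elements $e_a$, placed in degree $\nu_a$. By cohomology and base change, $V\otimes G\otimes R\to\cR$ defines a morphism $\Spec R\to\bar U$. It is $\Gm$-equivariant for the grading of $V$ by the $\nu_a$, and it restricts to $v$ on $\{s=1\}$ and to $tv$ on $\{s'=1\}$.

The pull-back of the tangent bundle of $\bar U$ is a graded projective $R$-module. By the graded Nakayama lemma it has a homogeneous basis, whose degrees $w_l$ are the tangent weights at the origin. In the resulting bases of the tangent lattices at $v$ and $tv$, the map $dt_v$ is diagonal with entries $z^{\pm w_l}$. Therefore
\begin{equation}\label{weights}
\Lambda(t,v)\,|\det dt_v|^{-1/2}=|z|^{-\frac12\sum|w_l|}.
\end{equation}
Let $r_i=\rk\gr_i$. Riemann--Roch gives $\chi(\gr_i,\gr_{i'})+\chi(\gr_{i'},\gr_i)=-2(g-1)r_ir_{i'}$, whatever the degrees and the torsion may be. The sequence \eqref{tangent} at the origin is equivariant, and $H^1(\cO)$ has weight zero. Hence
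$$\frac12\sum_l|w_l|=\sum_{a<b}|\nu_a-\nu_b|+(g-1)\sum_{i<i'}(i'-i)\,r_ir_{i'} .$$
By \eqref{reg}, $\gr_i\neq0$ exactly when $i$ is one of the $\nu_a$. The piece with $i=\max\nu_a$ is a subsheaf of $\bar E$, and the piece with $i=\min\nu_a$ is a subsheaf of $\bar E'$. Both therefore have positive rank, and the last term is at least $\max\nu_a-\min\nu_a$. So \eqref{weights} is at least $\Delta(t)\|t\|$.
\end{proof}

\section{Unstable strata}

We now show that $f$ dominates the direct image of every test form. We need this for sequences as well. Say that a decreasing sequence of test forms $\psi_1\ge\psi_2\ge\cdots$ on a chart is \emph{fading} if it tends to zero at every point whose bundle is moderate.

\begin{lemma}\label{contract}
Let $(\psi_m)$ be a decreasing sequence of test forms on a chart. Then there is a decreasing sequence $(\psi'_m)$ of test forms on another chart, supported at moderate bundles, with $u'_*\psi'_m=u_*\psi_m$ for all $m$. It can be chosen fading if $(\psi_m)$ is fading.
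\end{lemma}
\begin{proof}
Writing $\psi_m=h_m\psi_1$, we can transfer the whole sequence at once by \eqref{transfer}. The result is decreasing, and by dominated convergence it is fading if $(\psi_m)$ is.

Define the \emph{height} of a bundle to be the area between its Harder--Narasimhan polygon and the segment joining the endpoints. It is an upper semicontinuous function with values in $\frac12\zz_{\ge0}$. We argue by induction on the maximal height on $\supp\psi_1$. We may cut this support into finitely many compact open pieces and treat them separately. So it suffices to consider a small neighborhood of a point of the support whose bundle $E$ is not moderate.

Some step $P\subset E$ of the Harder--Narasimhan filtration, with quotient $Q$, satisfies
$$\mu_{\min}(P)-\mu_{\max}(Q)>2g-2 .$$
It is defined over $F$, since it is the only point of its Quot scheme and $\Hom(P,Q)=0$. By Serre duality $\Ext^1(Q,P)=0$, so $E=P\oplus Q$.

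Choose a smooth affine variety $S$ with a versal family of pairs $(P_s,Q_s)$, subject to $\det(P_s\oplus Q_s)=\det E$, which contains $(P,Q)$ at an $F$-point. After shrinking $S$, the polygons of $P_s$ and $Q_s$ lie on or below those of $P$ and $Q$. Then $\Hom(P_s,Q_s)=\Ext^1(Q_s,P_s)=0$. Put
$$D=\deg\mathcal{H}om(Q,P),\qquad\rho=(g-1)\rk P\,\rk Q>0 .$$
The spaces $\Ext^1(P_s,Q_s)$ form a vector bundle $W\to S$ of rank $D+\rho$, which we may assume trivial. It carries the universal extension
$$0\to Q_s\to E_w\to P_s\to0 .$$
The classifying map $u:W\to\cN$ is smooth because $\Ext^1(Q_s,P_s)=0$, and it is invariant under scaling of the fibers.

Under this scaling, a volume form on $W$ which is constant along the fibers has weight $D+\rho$. The line bundle $u^*\omega=\det R\Gamma(\cEnd E_w)$ is pulled back from $S$, and a generator coming from $S$ has weight $-\chi(P,Q)+\chi(Q,P)=2D$. After shrinking $S$ again, we get a positive locally constant section $\theta$ of $|\omega_W|\otimes|u^*\omega|^{-1/2}$ such that
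$$a^*\theta=|a|^{\rho}\,\theta\qquad(a\in F^\times).$$

Let $B=S_0\times O_F^{D+\rho}$, where $S_0\subset S(F)$ is a compact open neighborhood of $(P,Q)$, and let $\Sigma=B-\varpi B$. We transfer our sequence to $B$ and write it as $h_m\theta$. The zero section contains no stable bundle, and its complement in $B$ is the disjoint union of the sets $\varpi^i\Sigma$. Hence
$$u_*(h_m\theta)=u_*(h'_m\theta),\qquad h'_m(w)=1_\Sigma(w)\sum_{i\ge0}q^{-i\rho}\,h_m(\varpi^iw).$$
The functions $h'_m$ are locally constant, because $h_m$ is locally constant on the compact set $B$. They decrease with $m$. As $E_{\varpi^iw}\cong E_w$, the sequence $(h'_m\theta)$ is fading if $(h_m\theta)$ is.

It remains to see that the bundles on $\Sigma$ have smaller height than $E$. The polygon of $E_w$ lies on or below that of $E$. Let $P'\subset E_w$ be a subsheaf of the same rank as $P$, and let $\nu=\rk(P'\cap Q_s)$. Then
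$$\deg P'\le\deg P-\nu\,(\mu_{\min}(P)-\mu_{\max}(Q)).$$
If $\deg P'=\deg P$, then $\nu=0$ and $P'\to P_s$ is an isomorphism, so $w=0$. Thus for $w\in\Sigma$ the polygon of $E_w$ misses the vertex $(\rk P,\deg P)$, and the induction hypothesis applies.
\end{proof}

\begin{proposition}\label{dom}
For every test form $\psi$ there is a constant $C$ with $u_*\psi\le Cf$. For every fading sequence $(\psi_m)$ there are constants $\varepsilon_m\to0$ with $u_*\psi_m\le\varepsilon_mf$.
\end{proposition}
\begin{proof}
By Lemma \ref{contract}, applied to a constant sequence in the first case, we may assume that the forms are supported at moderate bundles. The first claim then follows from \eqref{compare} and Lemma \ref{psi0}. For the second, Dini's theorem shows that $\psi_m/\psi_1\to0$ uniformly on $\supp\psi_1$, and we apply the first claim to $\psi_1$.
\end{proof}

\section{Chains of modifications}

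Fix $0<r<n$ and put $H=H_{\epsilon_r}$. Let $\cC_N$ be the stack of chains of $N$ successive modifications of type $\epsilon_r$, and let $\sigma,\tau:\cC_N\to\cN$ give the first and the last bundle. Both maps are smooth and projective, with geometrically irreducible fibers. In characteristic $p$ we must check that long chains define a \emph{separable} correspondence.

\begin{lemma}\label{sep}
There is an $N$ such that $\tau:\sigma^{-1}(E)\to\cN$ is generically smooth for every moderate bundle $E$ over $k$.
\end{lemma}
\begin{proof}
For fixed $N$ the condition is open in $E$, and if it holds for $N$ then it holds for $N+1$. By quasi-compactness it suffices to find $N$ for a single $E$.

Choose a frame of $E$ in a Zariski neighborhood of $x$. The field $k((\zeta))$ has infinite transcendence degree over $k(X)$. So we can choose a summand $S\subset k[[\zeta]]^n$ of rank $n-r$ which is the graph of a matrix with entries algebraically independent over $k(X)$. Let $E'\subset E$ consist of the sections which lie in $S$ modulo $\zeta^N$. This is a point of the Schubert cell of type $N\epsilon_r$, which is an open subset of $\sigma^{-1}(E)$. The differential of $\tau$ at this point is the connecting map $\fa/(\fa\cap\fb)\to H^1(\cEnd E')$ of the sequence
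$$0\to\cEnd E'\to\cEnd E+\cEnd E'\to\fa/(\fa\cap\fb)\to0 .$$
Its cokernel is dual to
$$H^0\big(K_X\otimes(\cEnd E\cap\cEnd E')\big),$$
the space of Higgs fields on $E$ which preserve $S$ modulo $\zeta^N$.

These finite dimensional spaces decrease with $N$, so for large $N$ they consist of Higgs fields preserving $S$. By algebraic independence, a matrix over $k(X)$ which preserves $S$ preserves every subspace of dimension $n-r$, and hence is scalar. So the cokernel is dual to $H^0(K_X)\cdot\mathrm{id}$. This means that the image of the differential is the kernel of the trace, which is the tangent space of $\cN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Let $U$ be the chart of $\psi_0$. For $l\ge1$, the variety $U_l=\cC_l\times_{\tau,\cN}U$ is a chart via $\sigma$; call its classifying map $u_l$. It is projective over $U$. So by \eqref{BD} the form $\psi_0$ pulls back to a test form $\tilde\psi_l$ on $U_l$, and $H^lf\le u_{l*}\tilde\psi_l$. Proposition \ref{dom}, for $\epsilon_r$ and $\epsilon_{n-r}$, gives
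\begin{equation}\label{super}
Hf\le Cf,\qquad H_{\epsilon_{n-r}}f\le Cf .
\end{equation}
By Proposition \ref{L2} we have $0<f<\infty$ almost everywhere. Recall Schur's test: if a positive integral operator $R$ and its transpose satisfy $Rf\le C_1f$ and $R^tf\le C_2f$, then $\|R\|^2\le C_1C_2$. It follows from the Cauchy--Schwarz inequality on the correspondence defining $R$. Hence $H$ is bounded. By Lemma \ref{comm} all the $H_\lambda$ are bounded, they commute, and $H_\lambda^*=H_{\lambda^*}$. In particular they are normal.

Take $N$ as in Lemma \ref{sep}. Let $Z\subset\cC_N$ be the open subset where the two end bundles are stable and $(\sigma,\tau)$ is smooth. It is dense by Lemma \ref{sep}. Let $Y\subset U_{2N}(F)$ be the open set of points whose last $N$ steps form a chain in $Z$. Exhaust $Y$ by compact open sets $Y_1\subset Y_2\subset\cdots$, and let $Z_m\subset Z(F)$ be the image of $Y_m$, which is compact and open. Let $T_m$ be the operator obtained from $H^N$ by integrating only over the chains in $Z_m$. Since $(\sigma,\tau)$ is a submersion on $Z(F)$, the kernel of $T_m$ is locally constant with compact support. So $T_m$ has finite rank.

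The operator $R_m=H^N(H^N-T_m)$ is positive, and
$$R_mf\le u_{2N*}\big((1-1_{Y_m})\,\tilde\psi_{2N}\big).$$
Transfer the decreasing sequence $(1-1_{Y_m})\tilde\psi_{2N}$ by \eqref{transfer}, say to a second copy of $U_{2N}$. We claim that the result is fading. At a point with moderate bundle $E$, the transfer is an integral over the $F$-points of $\sigma^{-1}(E)\times_\cN U$, where $\sigma^{-1}(E)\subset\cC_{2N}$. By Lemma \ref{sep}, the map from $\sigma^{-1}(E)$ to $\cC_N$ given by the last $N$ steps is generically smooth. Hence the preimage of $Z$ is dense in $\sigma^{-1}(E)$, and almost every point of the domain of integration lies over $Y$. The claim follows by dominated convergence.

Proposition \ref{dom} now gives $R_mf\le\varepsilon_mf$ with $\varepsilon_m\to0$. On the other hand $R_m^tf\le C^{2N}f$ by \eqref{super}. By Schur's test $\|R_m\|\to0$. So $H^{2N}=\lim H^NT_m$ is compact. A normal operator with a compact power is compact, so $H$ is compact. Finally, every $H_\lambda$ with $\lambda\ne0$ is a nonempty product of operators $H_{\epsilon_r}$.
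\end{proof}

\section{The determinant class}\label{detclass}

We return to $PGL_n$. Since $\Pic(X-x)\cong J(F)$, the determinant of a bundle on $X-x$, taken up to twisting the bundle by line bundles, is an element of the profinite group
$$\Pi=J(F)/nJ(F).$$

\begin{proof}[Proof of Theorem \ref{mainB}(1)]
Let $p\nmid n$. Multiplication by $n$ is \'etale and $J(F)$ is compact, so $\Pi$ is finite. The group $\Br(X)[n]$ is finite too. Indeed it is a quotient of $H^2(X,\mu_n)$, which is finite by the Hochschild--Serre spectral sequence, because finite Galois modules of order prime to $p$ over $F$ have finite cohomology.

Choose one algebra $\cA$ of degree $n$ in each Brauer class which contains one, and one line bundle $L$ in each class of $\Pi$. Every Azumaya algebra of degree $n$ in the class of $\cA$ has the form $\mathcal{E}nd_\cA E$, where $E$ is unique up to tensoring with a line bundle. For each pair $(\cA,L)$ the map $E\mapsto\mathcal{E}nd_\cA E$ is an \'etale morphism $\cN\to\cB$, since $\cEnd E$ is the direct sum of $\cO$ and the trace-free part. Let $\bN^\circ\subset\bN$ be the preimage of $M(F)$. Its complement has measure zero.

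The images of the manifolds $\bN^\circ$ partition $M(F)$ into finitely many open sets. Each of them is the quotient of $\bN^\circ$ by a free action of the finite group $J(F)[n]$. The correspondences $\cZ_\lambda$ and the isomorphism \eqref{BD} pull back from $\cB$ to $\cN$. Hence pull-back identifies $L^2(M(F))$, up to a constant factor in the norm, with the finite direct sum
$$\bigoplus_{(\cA,L)}L^2(\bN)^{J(F)[n]},$$
compatibly with the Hecke operators. Now apply Theorem \ref{mainA}.
\end{proof}

Suppose now that $p\mid n$. Let $M_0\subset M(F)$ be the set of points which come from ordinary vector bundles $E$ over $F$, and let $\delta:M_0\to\Pi$ send such a point to the class of $\det E|_{X-x}$.

\begin{lemma}\label{null}
If $p\mid n$, then $M_0$ is open and nonempty, $\delta$ is continuous, and every fiber of $\delta$ has measure zero.
\end{lemma}
\begin{proof}
Choose countably many smooth versal families $U$ of vector bundles of rank $n$, with varying determinant, whose $F$-points include all such bundles over $F$. The maps $U\to\cB$ and $\det:U\to\Pic_{X/F}$ are smooth, because $H^1(\cEnd E)$ surjects onto both $H^1(\cEnd E/\cO)$ and $H^1(\cO)$. With Lemma \ref{dense}, this shows that $M_0$ is open and nonempty and that $\delta$ is continuous. It also reduces the last claim to showing that $nJ(F)$ has measure zero in $J(F)$.

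The differential of multiplication by $n$ is identically zero. So in a small coordinate ball we have $|[n]a-[n]b|\le C|a-b|^2$. For every $m$, the image of this ball is therefore covered by $O(q^{gm})$ balls of radius $O(q^{-2m})$. Their total volume is $O(q^{-gm})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}(2)]
Suppose that a compact operator $\tilde H$ agrees with $H_\lambda$ as in the statement. A modification of the projective bundle of $E$ is the projective bundle of a vector bundle which equals $E$ on $X-x$. Thus modifications preserve $M_0$ and the value of $\delta$. It follows that $\tilde H$ preserves $L^2(M_0)$. Its restriction $\tilde H_0$ is nonzero, because the fibers of $\sigma$ over $M_0$ are split Schubert cells, and so $\cZ_\lambda$ has a nonempty open set of $F$-points with both ends in $M_0\cap M'(F)$.

For a continuous character $\chi$ of $\Pi$, let $m_\chi$ be multiplication by the locally constant function $\chi\circ\delta$. These unitary operators commute with each other and with $\tilde H_0$. The nonzero compact operator $\tilde H_0^*\tilde H_0$ has a nonzero finite dimensional eigenspace. It is stable under all the $m_\chi$, so it contains a common eigenvector $\varphi\ne0$. The characters of $\Pi$ are countable in number and separate points. Hence $\varphi$ vanishes almost everywhere outside a single fiber of $\delta$. This contradicts Lemma \ref{null}.
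\end{proof}

\begin{remark}
The counterexample extends to every split simple group $G$ for which $p$ divides the order of $\pi_1(G)$, under the standing assumption of \cite{EFK} that regularly stable bundles are dense. Take a central isogeny $\tilde G\to G$ of split semisimple groups with kernel $\mu_p$, and put $\hat G=(\tilde G\times\Gm)/\mu_p$. The character $(h,a)\mapsto a^p$ of $\hat G$ is smooth, since its kernel is $\tilde G$. The last two proofs then apply with $\hat G$, this character and $J(F)/pJ(F)$ in place of $GL_n$, the determinant and $\Pi$. A modification of a bundle which lifts to $\hat G$ lifts again, because $\Br(X)\to\Br(X-x)$ is injective.
\end{remark}

\begin{remark}
Conjecture 1.2 of \cite{EFK} has a further part, which asks that the $H_\lambda$, as $\lambda$ and $x$ vary, have no common kernel. Theorems \ref{mainA} and \ref{mainB} do not address it. Some care with twisted bundles is needed there: if $\cA$ comes from a division algebra over $F$, its bundles have no modification of type $\lambda\neq0$ at any rational point (compare \cite{Ka}).
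\end{remark}

\end{document}
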